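\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\bH}{\mathbf H}
\newcommand{\bh}{\mathbf h}
\newcommand{\bJ}{\mathbf J}
\newcommand{\dd}{\mathrm d}
\newcommand{\res}{\operatorname{res}}

\begin{document}
\title{Classification of integrable dispersive perturbations of the Hopf equation and universality of the Hodge hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study formal perturbations of the Hopf equation $u_t=uu_x$ which are integrable to all orders. We prove that such a perturbation is determined, up to a Miura transformation, by its linear dispersion relation, as soon as the latter is non-trivial. In the absence of viscosity the dispersion relation is odd. Every odd relation with non-vanishing cubic coefficient is realized by a change of independent variables in the KdV hierarchy. We find the free functional parameters of the Hamiltonian perturbations, and we show that the tau-symmetric ones with non-trivial dispersion are exactly the Hodge hierarchies. This is in accordance with conjectures of Dubrovin, of Arsie, Lorenzoni and Moro, and of Dubrovin, Liu, Yang and Zhang. We also show that the last two conjectures fail when the dispersion relation is trivial, by constructing counterexamples which start at order $\e^{18}$.
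\end{abstract}

\section{Introduction}

The Hopf equation
\begin{equation}\label{hopf}
u_t=uu_x
\end{equation}
commutes with all the flows $u_s=f(u)u_x$. It has the Hamiltonian form $u_t=\p_x\,\delta H/\delta u$ with $H=\int u^3/6\,dx$. Up to order $\e^4$ and up to canonical transformations, its Hamiltonian perturbations are given by \cite{Dub1}
\begin{equation}\label{Heps}
H_\e=\int\Big[\frac{u^3}{6}-\e^2\frac{c(u)}{24}u_x^2+\e^4p(u)u_{xx}^2\Big]dx .
\end{equation}
The choice $c=1$, $p=0$ gives the Korteweg--de Vries (KdV) equation.

Dubrovin observed that the commuting flows survive to this order for all $c$ and $p$. This approximate integrability led him to conjecture that the break-up of a generic solution is described by the second member of the Painlev\'e I hierarchy. Claeys and Grava \cite{CG} proved the conjecture for KdV by means of its exact integrability, and they pointed out that exact integrability seems to be lost for generic $c$ and $p$. One is thus led to the classification problem underlying Dubrovin's program: which perturbations of (\ref{hopf}) are integrable to all orders, and how are they related to KdV?

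\medskip

The answer is known for bi-Hamiltonian perturbations, which depend on one function of $u$ \cite{LZ2,CPS}. Without a second Poisson bracket, computations at low orders have produced three conjectures.
\begin{itemize}
\item Dubrovin \cite{Dub2} found that integrability constrains the terms beyond (\ref{Heps}) but leaves new functions free. The integrable Hamiltonian perturbations are expected to depend on an infinite sequence of arbitrary functions of $u$, starting with $c$ and $p$.
\item Arsie, Lorenzoni and Moro \cite{ALM} conjectured that two integrable perturbations with the same quasilinear part are Miura equivalent, and that the coefficients of this part are the free parameters of integrable dispersive conservation laws.
\item Dubrovin, Liu, Yang and Zhang \cite{DLYZ} conjectured that every non-trivial tau-symmetric deformation is equivalent to the hierarchy which governs Hodge integrals on the moduli spaces of curves. This is known as the Hodge universality conjecture.
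\end{itemize}
Liu and Zhang \cite{LZ1} obtained normal forms and quasi-triviality for scalar perturbations. Large families of integrable examples were constructed by Yang and Zagier \cite{YZ} and by Buryak and Rossi \cite{BR}. The latter also proved a weak form of the third conjecture and reduced its main part to the second one. To our knowledge the conjectures themselves have remained open.

\medskip

The aim of this paper is to solve the classification problem for dispersive perturbations. We show that all three predictions are correct when the dispersion is non-degenerate, and that the second and third are false when it vanishes.

Our point of view should be compared with Kodama's normal form theory \cite{Kod,KM}, in which a weakly dispersive wave equation is treated as a perturbation of KdV and is simplified by transformations containing terms such as $u_x\p_x^{-1}u$. Similar bilocal generators produce integrable deformations of spin chains \cite{BBL} and of quantum field theories \cite{SZ}. We prove that, at every order, transformations of this kind account for all the integrable perturbations of KdV.

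\subsection{Statement of results}

We write $u_0=u$, $u_j=\p^ju$, $\p=\p_x$, and we denote by $\A$ the ring of formal series in $u_0,u_1,\dots$ with complex coefficients. The parameter $\e$ only counts derivatives, and we usually set $\e=1$. Let $\I\subset\A$ consist of the series in which every monomial contains a factor $u_j$ with $j\geq1$, and $\I^2$ of those in which every monomial contains two such factors. Functionals $\int h$ are elements of $\A/(\p\A+\mathbb C)$. We put
\[
\p_X=\sum_{j\geq0}(\p^jX)\frac{\p}{\p u_j},\qquad [X,Y]=\p_XY-\p_YX,\qquad
\{F,G\}=\int\frac{\delta F}{\delta u}\,\p\frac{\delta G}{\delta u}.
\]
A \emph{Miura transformation} is a substitution $u\mapsto u+G$ with $G\in\I$. These substitutions are exactly the maps $\exp\p_G$ with $G\in\I$. Those which preserve the bracket $\{\,,\}$ are called canonical.

\begin{definition}
A \emph{perturbation} of the Hopf equation is an equation $u_t=K$, where $K-uu_1$ contains only monomials with at least two derivatives. It is \emph{integrable} if for each $p\geq0$ there is $X_p$ with $[K,X_p]=0$ such that $X_p-u^pu_1/p!$ contains only such monomials.

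The \emph{dispersion relation} of $X\in\I$ is
\[
\omega_X(k,u)=\sum_{j\geq1}x_j(u)k^j,\qquad\mbox{where }X\equiv\sum_{j\geq1}x_j(u)u_j \pmod{\I^2}.
\]
For a functional $F$ we write $\omega_F$ for the dispersion relation of $\p\,\delta F/\delta u$.
\end{definition}

Thus $\omega_K$ describes the linearization of the equation at a constant solution, and it is the quasilinear part of \cite{ALM}. Since $[\I,\I]\subset\I^2$, it is invariant under Miura transformations.

\begin{theorem}\label{thm: general}
Let $K$ be an integrable perturbation with $\omega_K\neq uk$.
\begin{itemize}
\item[(a)] Every integrable perturbation with the same dispersion relation is Miura equivalent to $K$.
\item[(b)] If the coefficient of $k^2$ in $\omega_K$ vanishes identically, then
\begin{equation}\label{odd}
\omega_K=uk+\sum_{m\geq1}\omega_m(u)k^{2m+1},\qquad \omega_1\not\equiv0 .
\end{equation}
\item[(c)] Conversely, every series (\ref{odd}) with $\omega_1(0)\neq0$ is the dispersion relation of an integrable perturbation. Up to a rescaling, this perturbation is obtained from the KdV hierarchy by the change of independent variables (\ref{times}). It is Miura equivalent to a hierarchy of conservation laws.
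\end{itemize}
\end{theorem}

An \emph{integrable Hamiltonian perturbation} is a functional $\bH=\int(u^3/6+h)$, $h\in\I$, which Poisson commutes with functionals $\bH_p=\int(u^{p+2}/(p+2)!+h^{(p)})$, $h^{(p)}\in\I$, for all $p\geq0$. Its dispersion relation is odd in $k$, and we denote the coefficients by $\omega_m$ as in (\ref{odd}).

\begin{theorem}\label{thm: Ham}
For any power series $\omega_1,\omega_2,\omega_4,\omega_6,\omega_8,\dots$ in $u$ with $\omega_1(0)\neq0$, there is an integrable Hamiltonian perturbation whose dispersion relation has these coefficients. It is unique up to canonical transformations.
\end{theorem}

\begin{remark}
For (\ref{Heps}) one has $\omega_1=c/12$ and $\omega_2=2p$. The Hamiltonians which we construct contain only even powers of $\e$, and they can be brought to the form (\ref{Heps}) modulo $\e^6$. Hence, for all $c$ and $p$ with $c(0)\neq0$, the Hamiltonian (\ref{Heps}) can be made integrable to all orders by corrections of order $\e^6$ and higher.
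\end{remark}

Following \cite{DLYZ}, a \emph{tau-symmetric deformation} consists of a Poisson operator $P=\p+O(\e)$ and of densities $\bh_p\in u^{p+2}/(p+2)!+\I$, $p\geq-1$. The functionals $\bH_p=\int\bh_p$ are required to be in involution, and the flows $X_p=P\,\delta\bH_p/\delta u$ are required to satisfy
\begin{equation}\label{tau}
X_{-1}=0,\qquad X_0=u_1,\qquad \p_{X_q}\bh_{p-1}=\p_{X_p}\bh_{q-1},\qquad p,q\geq0 .
\end{equation}
Two such deformations are \emph{equivalent} if, after a Miura transformation, they have the same operator $P$ and their densities $\bh_{p-1}$ differ by $\p\,\p_{X_p}A$ for some $A\in\A$. In the coordinate $w=\bh_{-1}$ this is a normal Miura transformation $w\mapsto w+\p^2A$.

The basic example comes from the Hodge potential
\begin{equation}\label{hodge}
\mathcal H=\sum_{g,n}\frac{\e^{2g-2}}{n!}\sum_{i_1,\dots,i_n}t_{i_1}\cdots t_{i_n}
\int_{\overline{\mathcal M}_{g,n}}\psi_1^{i_1}\cdots\psi_n^{i_n}\,
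e^{\sum_{l\geq1}s_l\,\mathrm{ch}_{2l-1}(\mathbb E)} .
\end{equation}
For each $s=(s_1,s_2,\dots)$, the series $w=\e^2\p_{t_0}^2\mathcal H$, with $x=t_0$, solves a tau-symmetric deformation whose coefficients are polynomials in $s$ \cite{BPS,DLYZ}. This is the \emph{Hodge hierarchy}. For $s=0$ it is the KdV hierarchy \cite{Kon}.

\begin{theorem}\label{thm: Hodge}
Every tau-symmetric deformation with $\omega_{X_1}\neq uk$ is, after a rescaling of $\e$, equivalent to the Hodge hierarchy for exactly one value of $s$.
\end{theorem}

The condition on the dispersion relation cannot be dropped.

\begin{theorem}\label{thm: counter}
For every $g\geq9$ there is a tau-symmetric deformation with $P=\p$ and
\[
\bH_1=\int\Big[\frac{u^3}{6}+\e^{2g}u_{xx}^g+O(\e^{4g})\Big]dx,\qquad \omega_{X_1}=uk .
\]
It is Miura equivalent neither to the Hopf hierarchy nor to a rescaled Hodge hierarchy.
\end{theorem}

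\begin{remark}
All our statements are formal in $\e$. In the viscous case we prove only the uniqueness statement (a), and we do not classify the perturbations with $\omega_K=uk$. In \cite{Dub2,DLYZ} the proposed parameters are coefficients in a normal form of the Hamiltonian, such as those of $u_{xx}^g$. We use the Miura invariants $\omega_m$ instead, and we do not compute the change from one set of parameters to the other.
\end{remark}

The main idea is to expand around KdV instead of around the Hopf equation, by giving $u$ the weight of two derivatives. The problem then becomes finite-dimensional in each weight. Divisibility arguments, in the spirit of \cite{ZS,SW}, show that an infinitesimal deformation is determined by its terms of degree at most three in $u$. This bounds the number of deformations from above, and an explicit construction attains the bound. For Theorem \ref{thm: counter} we show that the obstructions to integrability vanish once $u_{xx}$ is inverted, and that for $g\geq9$ negative powers of $u_{xx}$ are excluded by homogeneity.

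\subsection{Outline for the rest of the paper}

In Section \ref{sec: prelim} we recall the normal form, determine the possible leading parts of an integrable perturbation, and fix notation for KdV. Section \ref{sec: def} contains the construction of deformations of KdV and the proof that infinitesimally there are no others. Theorems \ref{thm: general}, \ref{thm: Ham} and \ref{thm: Hodge} are deduced in Section \ref{sec: proofs}. Theorem \ref{thm: counter} is proved in Section \ref{sec: counter}. The arguments of Sections \ref{sec: prelim} and \ref{sec: def} are valid over any algebraically closed field of characteristic zero.

\section{Preliminaries}\label{sec: prelim}

\subsection{Normal form}

We define derivations $L_m$ of the polynomial ring in $u_1,u_2,\dots$ by
\begin{equation}\label{Lm}
\p_{f(u)u_1}=f(u)\p+\sum_{m\geq1}f^{(m)}(u)L_m .
\end{equation}
Then $[uu_1,G]=(L_1-u_1)G$. By the Leibniz rule,
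\[
L_1-u_1=u_1(E-1)+L',\qquad E=u_1\frac{\p}{\p u_1}+\sum_{j\geq2}(j+1)u_j\frac{\p}{\p u_j},
\]
where $L'$ preserves the degree in $u_1$. The operator $E-1$ multiplies each monomial by a number, which is non-zero unless the monomial has exactly one derivative. Looking at the top power of $u_1$, we obtain two facts which go back to \cite{LZ1}.
\begin{itemize}
\item[(N1)] If $G$ has exactly $D\neq1$ derivatives and $[uu_1,G]$ does not depend on $u_1$, then $G=0$.
\item[(N2)] If $R$ has exactly $D+1\geq3$ derivatives, then $R-[uu_1,G]$ does not depend on $u_1$ for some $G$ with $D$ derivatives.
\end{itemize}
By (N1), a symmetry of a perturbation is determined by its part with one derivative. Similarly, a conserved functional is determined by its part without derivatives. Indeed, if $\int h$ has $D\geq1$ derivatives and is conserved by (\ref{hopf}), then $\p\,\delta h/\delta u$ commutes with $uu_1$, so that $\int h=0$. In particular the functionals $\bH_p$ of an integrable Hamiltonian perturbation are in involution.

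We say that a perturbation is in \emph{normal form} if its terms with at least three derivatives do not depend on $u_1$. By (N2), every perturbation is Miura equivalent to one in normal form.

\begin{lemma}\label{lem: normal}
Let $K$ and $\tilde K$ be Miura equivalent and in normal form. If for each power series $f$ there is a symmetry of $K$ with leading term $f(u)u_1$, then $K=\tilde K$.
\end{lemma}

\begin{proof}
Write $\tilde K=e^{\operatorname{ad}G}K$. After composing with the exponential of a symmetry of $K$, we may assume that all terms of $G$ have at least two derivatives. Let $G_D$ be the part of $G$ with fewest derivatives. Then $[G_D,uu_1]$ is the part of $\tilde K-K$ with $D+1$ derivatives, so it does not depend on $u_1$. By (N1), $G_D=0$.
\end{proof}

\subsection{The leading part of an integrable perturbation}

Let $X^{(n)}$ be the part of $X$ which has degree $n$ in $u_0,u_1,\dots$. We write $X=O(u^n)$ if the parts of lower degree vanish. The \emph{symbol} $\hat X^{(n)}$ is obtained by replacing $u_{j_1}\cdots u_{j_n}$ with the symmetrization of $k_1^{j_1}\cdots k_n^{j_n}$. The symbol of $[u_m,X^{(n)}]$ is $-\Delta_m\hat X^{(n)}$, where
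\[
\Delta_m=(k_1+\dots+k_n)^m-k_1^m-\dots-k_n^m .
\]
In the same way, functionals of degree $n+1$ correspond to symmetric polynomials on the hyperplane $k_0+\dots+k_n=0$, and $\p_{u_m}$ multiplies them by $-\Delta_m$.

\begin{lemma}\label{lem: coprime}
For $N\in\{2,3\}$ and $n\geq N+1$, the polynomials $\Delta_N$ and $\Delta_{2N-1}$ are coprime.
\end{lemma}

\begin{proof}
Setting the extra variables equal to zero, we may assume that $n=N+1$. For $N=2$ we have $\Delta_3=3(k_1+k_2)(k_1+k_3)(k_2+k_3)$, and none of these factors divides $\Delta_2$. For $N=3$, let $e_j$ be the elementary symmetric functions of $k_0,\dots,k_4$ on the hyperplane $e_1=0$. Then $\Delta_3=-3e_3$ and $\Delta_5=5e_2e_3-5e_5$. A common factor would divide $e_5=k_0\cdots k_4$, but no $k_i$ divides $e_3$.
\end{proof}

Let $K$ be an integrable perturbation with $\omega_K(k,0)=\gamma k^N+O(k^{N+1})$, $\gamma\neq0$. We give $u_j$ the \emph{weight} $N-1+j$. The \emph{degree} of a vector field is its weight minus $N-1$, so that degrees add under the bracket. From now on, dots stand for terms of higher weight. We have
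\[
K=K_1+\dots,\qquad K_1=uu_1+\gamma u_N,
\]
and $\gamma$ can be given any non-zero value by rescaling $x$ and $t$.

The part of lowest weight of $X_p$ commutes with $K_1$. By (N1) it contains a term $u^qu_1$, so that $q=p$. We denote this part by $K_p$. It has a non-zero linear term, because $\Delta_N\neq0$ for $n\geq2$. Again by (N1), every homogeneous symmetry of $K_1$ is a multiple of some $K_p$. The weight of $K_p$ tends to infinity with $p$, so infinite linear combinations of the $X_p$ converge. Hence Lemma \ref{lem: normal} applies to $K$.

\begin{lemma}\label{lem: N}
We have $N=2$ or $N=3$.
\end{lemma}

\begin{proof}
Take $\gamma=1$ and $M=2N-1$. By homogeneity, $K_2=au_M+Y+\frac12u^2u_1$ with $Y$ quadratic. The quadratic part of $[K_1,K_2]=0$ reads
\begin{equation}\label{quad}
2\Delta_N\hat Y=a(k_1+k_2)\Delta_M .
\end{equation}
Since $\p K_1/\p u=u_1$, the field $\p K_2/\p u$ commutes with $K_1$, and so it equals $K_1$. Therefore $2\hat Y(k,0)=k^N$, and letting $k_2\to0$ in (\ref{quad}) gives $a=N/M$.

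The cubic part of $[K_1,K_2]=0$ at $k_1=k_2=k_3=1$ is
\[
\tfrac12(3^N-3)=2\hat Y(1,2)-3\hat Y(1,1).
\]
Put $\alpha=2^{N-1}$ and $\beta=3^{N-1}$. By (\ref{quad}) the right hand side equals
\[
3a\Big(\frac{3\beta^2-2\alpha^2-1}{3\beta-2\alpha-1}-1-\alpha\Big)=\frac{9a(\beta-1)(\beta-\alpha)}{3\beta-2\alpha-1}.
\]
Thus $3\beta-2\alpha-1=6a(\beta-\alpha)$, that is, $3^N=(N+1)2^N-2N+1$. This is impossible for $N\geq4$, where $3^N>(N+1)2^N$.
\end{proof}

\subsection{The KdV hierarchy}

For $N=3$ we take $K_1=uu_1+u_3/12$, and the $K_p$ are the KdV flows. We recall their standard properties \cite{Dickey}. One has $K_p=\p h_{p-1}$ and $h_{p-1}=\delta H_p/\delta u$, where $H_p=\int h_p$, $h_{-1}=u$ and
\begin{equation}\label{lenard}
(2p+1)\p h_{p-1}=\Big(\frac14\p^3+2u\p+u_1\Big)h_{p-2},\qquad p\geq1 .
\end{equation}
The flow $K_p$ has degree $2p+1$, and $H_p$ has weight $2p+4$. The dispersion relation of $K_p$ is
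\begin{equation}\label{Omega}
\Omega_p(k,u)=\sum_{a=0}^p\gamma_a\frac{u^{p-a}}{(p-a)!}k^{2a+1},\qquad \gamma_a=\frac{1}{4^a(2a+1)!!}.
\end{equation}
The fluxes $\Theta_{pq}$, defined by $\p\Theta_{pq}=\p_{K_p}h_{q-1}$, have weight $2(p+q+1)$. They satisfy
\[
\p_{K_l}\Theta_{pq}=\p_{K_p}\Theta_{lq},\qquad
\Theta_{pq}\equiv\frac{u^{p+q+1}}{p!\,q!\,(p+q+1)}\pmod\I .
\]

Let $V_r$ be the span of the monomials $k^{2m+1}u^{r-m}$, $0\leq m\leq r$. We define a linear map from the homogeneous polynomials $\phi(\lambda,\mu)$ of degree $r$ to $V_r$ by
\[
\Phi(\phi)=\sum_{a\geq0}\gamma_ak^{2a+1}\,\p_\lambda^a\Big(1+\frac{k^2}{4}\p_\mu\Big)\phi\,\Big|_{\lambda=\mu=u}.
\]
Then
\begin{equation}\label{Phi1}
\Phi\Big(\frac{\lambda^i\mu^l}{i!\,l!}\Big)=\Omega_iT_l,\qquad T_l=\frac{u^l}{l!}+\frac{k^2}{4}\frac{u^{l-1}}{(l-1)!},\qquad T_0=1 .
\end{equation}
Moreover, with $\gamma_{-1}=0$,
\begin{equation}\label{Phi2}
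\Phi\big((\lambda-\mu)^m\phi\big)=m!\Big(\gamma_m-\frac{\gamma_{m-1}}{4}\Big)\phi(u,u)\,k^{2m+1}+O(k^{2m+3}).
\end{equation}
The constant in (\ref{Phi2}) is never zero, since $\gamma_{m-1}/4=(2m+1)\gamma_m$ for $m\geq1$. Hence $\Phi$ is bijective, and the products $\Omega_{r-l}T_l$, $0\leq l\leq r$, form a basis of $V_r$.

\section{Deformations of the KdV hierarchy}\label{sec: def}

\subsection{Change of independent variables}

Fix constants $\sigma_{ij}$ ($i,j\geq0$), $a_p$ ($p\geq1$) and $b_p$ ($p\geq2$), and put $a_0=b_1=1$, $b_0=0$. On a solution of the KdV hierarchy the forms
\begin{equation}\label{times}
d\tilde t_i=dt_i-\sum_{j,p}\sigma_{ij}\Theta_{pj}\,dt_p
\end{equation}
are closed. We will use $\sum a_p\p/\p\tilde t_p$ and $\sum b_p\p/\p\tilde t_p$ as the new space and time derivatives.

To do this algebraically, let $M_{pi}=\delta_{pi}-\sum_j\sigma_{ij}\Theta_{pj}$. The inverse matrix $C$ is given by a Neumann series, which converges because $M_{pi}-\delta_{pi}$ has weight at least $2p+2$. We define derivations of $\A$ by
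\[
Y_p=\sum_iC_{pi}\,\p_{K_i}.
\]
Apply $Y_p$ to the identity $\sum_lC_{ql}M_{li}=\delta_{qi}$ and antisymmetrize in $p,q$. Since $\p_{K_{l'}}M_{li}$ is symmetric in $l,l'$, we find $Y_pC_{ql}=Y_qC_{pl}$. Hence the $Y_p$ commute.

Let $\tilde\p=\sum a_pY_p$. The elements $\tilde u_n=\tilde\p^nu=u_n+\dots$ are new coordinates on $\A$, and they define the same ideal $\I$. The $Y_p$ commute with $\tilde\p$, so in these coordinates they are evolutionary. Dropping the tildes on the coordinates, we obtain commuting vector fields
\begin{equation}\label{model}
Y_pu=K_p+\dots,\qquad \tilde K=\sum_pb_pY_pu=K_1+\dots,
\end{equation}
all of which lie in $\I$ and contain only terms of odd degree. We say that $\sigma_{ij}$ with $i+j=r-2$, $a_{r-1}$ and $b_r$ are the parameters of \emph{level} $r$, for $r\geq2$. They affect $\tilde K$ only in degrees at least $2r+1$.

\begin{proposition}\label{prop: model}
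The component of $\omega_{\tilde K}$ in $V_r$ is
\begin{equation}\label{level}
b_r\Omega_rT_0-a_{r-1}\Omega_{r-1}T_1-\sum_{i+j=r-2}\sigma_{ij}\Omega_iT_{j+2}
\end{equation}
plus a polynomial in the parameters of lower level, without constant term. Consequently every series (\ref{odd}) with $\omega_1(0)=1/12$ equals $\omega_{\tilde K}$ for exactly one choice of the parameters. For this choice $\tilde K$ is an integrable perturbation, and it is Miura equivalent to a hierarchy of conservation laws.
\end{proposition}

\begin{proof}
On $\I/\I^2$ the derivation $\p_{K_i}$ acts as multiplication by $\Omega_i$. Therefore
\[
\omega_{\tilde K}(\tilde k,u)=\sum_{p,i}b_pC_{pi}\Omega_i(k,u),\qquad
\tilde k=\sum_{p,i}a_pC_{pi}\Omega_i(k,u),
\]
where $C_{pi}$ is taken modulo $\I$. The part of $\omega_{\tilde K}$ which is linear in the parameters is
\[
\sum_{p\geq2}b_p\Omega_p-\sum_{p\geq1}a_p\Omega_p\,\p_k\Omega_1+\sum_{i,j}\sigma_{ij}\Omega_i\big(\Theta_{1j}-\Theta_{0j}\,\p_k\Omega_1\big).
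\]
We have $\p_k\Omega_1=T_1$, and $\Theta_{1j}-\Theta_{0j}T_1\equiv-T_{j+2}$ modulo $\I$. This gives (\ref{level}), and the statement on the remaining terms follows from homogeneity. Since the $\Omega_{r-l}T_l$ form a basis of $V_r$, the parameters are found level by level. Infinite linear combinations of the fields $Y_pu$ provide the symmetries $X_p$.

Finally, $\sum_iC_{pi}\Theta_{ij}$ is the $p$-th component of a closed form in the new times. Hence $\sum_{p,i}a_pC_{pi}\Theta_{ij}=h_{j-1}+\dots$ is a conserved density for all the flows. A linear combination of these densities lies in $u+\I$, and we take it as the new dependent variable.
\end{proof}

\subsection{Hamiltonian deformations}

We extend our notation by $h_{-2}=1$, $\Omega_{-1}=\Omega_{-2}=0$, $J_j=\Theta_{1,j+1}$ for $j\geq-1$, and $J_{-2}=0$. Thus $\p_{K_1}h_j=\p J_j$ for all $j\geq-2$. To an antisymmetric homogeneous polynomial $\Psi$ of degree $r+1\geq3$ we associate a functional of weight $2r+4$:
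\[
\Psi(\lambda,\mu)=\sum_{i,j\geq-2}\psi_{ij}\frac{\lambda^{i+2}\mu^{j+2}}{(i+2)!\,(j+2)!},\qquad
Q_\Psi=\sum_{i,j}\psi_{ij}\int h_iJ_j .
\]
Let $\mathcal Q_r$ be the span of $H_r$ and of these functionals.

\begin{lemma}\label{lem: flow}
Let $\bH_p=H_p+\dots$, $p\geq-1$, be in involution, and let $Q\in\mathcal Q_r$. Then there are functionals $\tilde\bH_p$ in involution such that $\tilde\bH_p-\bH_p$ has weight at least $2p+2r+2$, and $\tilde\bH_1-\bH_1=Q+\dots$.
\end{lemma}

\begin{proof}
For $Q=H_r$ we add $\bH_r$ to $\bH_1$. It remains to treat $Q=Q_\Psi$. Fix a linear, weight preserving choice of densities for functionals, with $H_p\mapsto h_p$. Let $\bh_j$ be the density of $\bH_j$, put $\bh_{-2}=1$, and let $X_p$ be the flow of $\bH_p$. Define $\bJ_{pj}$, without constant term, by $\p_{X_p}\bh_j=\p\bJ_{pj}$. We solve
\begin{equation}\label{ode}
\frac{d\bH_p}{d\tau}=\sum_{i,j}\psi_{ij}\int\bh_i\bJ_{pj}
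\end{equation}
in powers of $\tau$.

Suppose that the $\bH_p$ are known and in involution modulo $\tau^n$. Then the $\bJ_{pj}$ are defined modulo $\tau^n$, and (\ref{ode}) determines the $\bH_p$ modulo $\tau^{n+1}$. Modulo $\tau^n$,
\[
\p_{X_q}\frac{d\bH_p}{d\tau}=\sum_{i,j}\psi_{ij}\int\big(\p\bJ_{qi}\cdot\bJ_{pj}+\bh_i\,\p_{X_q}\bJ_{pj}\big).
\]
This is symmetric in $p,q$: the first term by the antisymmetry of $\psi$, and the second because the flows commute. Hence $\frac{d}{d\tau}\{\bH_p,\bH_q\}=0$ modulo $\tau^n$, which closes the induction. Each power of $\tau$ raises the weight by at least $2r-2$, so we may set $\tau=1$.
\end{proof}

Let $\mathcal M=\{0,1\}\cup\{2,4,6,\dots\}$. We denote by $\pi$ the projection of $V_r$ onto the span of the monomials $k^{2m+1}u^{r-m}$ with $m\in\mathcal M$. This span has dimension $\lfloor r/2\rfloor+2$.

\begin{lemma}\label{lem: onto}
The map $Q\mapsto\pi\omega_Q$ sends $\mathcal Q_r$ onto $\pi V_r$.
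\end{lemma}

\begin{proof}
Being the gradient of a conserved functional, $h_j$ solves the adjoint linearized equation $\p_{K_1}h_j=u\p h_j+\p^3h_j/12$. Together with (\ref{lenard}) this gives
\[
\int J_j=(2j+5)H_{j+1}-\int u\frac{\delta H_{j+1}}{\delta u},\qquad j\geq-1 .
\]
The last term multiplies each monomial of $H_{j+1}$ by its number of factors. In the remaining formulas of this proof, $h_j$ and $J_j$ are taken modulo $\I$, so that $J_j=uh_j-h_{j+1}$. By (\ref{Omega}), the dispersion relation of $\int J_j$ is
\begin{equation}\label{Xi}
\Xi_j=(2j+3-u\p_u)\Omega_{j+1}=\Omega_jT_1+kh_j' .
\end{equation}
The last expression is also valid for $j=-2$.

To compute $\omega_{Q_\Psi}$ we need the quadratic part of $Q_\Psi$ at a constant $u$. The linearization of the flux $J_j$ is that of $h_j$ multiplied by the symmetric operator $u+\p^2/12$. Therefore the products of two linearizations cancel, by the antisymmetry of $\psi$. What remains is
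\[
\omega_{Q_\Psi}=\sum_{i,j}\psi_{ij}(h_i\Xi_j+J_j\Omega_i)=\sum_{i,j}\psi_{ij}(-\Omega_iT_{j+3}+kh_ih_j').
\]
By (\ref{Phi1}), this equals $-\Phi(\p_\lambda^2\int_0^\mu\Psi\,d\mu)+k\Psi_\mu(u,u)$. Adding a multiple of $H_r$ to $Q_\Psi$, we can replace the lower limit of integration by $\lambda$.

Take $\Psi=(\lambda-\mu)^{m+1}(\lambda+\mu)^{r-m}$ with $m$ even and $2\leq m\leq r$. Then $\Psi_\mu(u,u)=0$, and $\p_\lambda^2\int_\lambda^\mu\Psi\,d\mu$ vanishes to order exactly $m$ on the diagonal. By (\ref{Phi2}) we obtain an element of $\mathcal Q_r$ whose dispersion relation starts with a non-zero multiple of $k^{2m+1}u^{r-m}$.

It remains to treat $m=0,1$. The functionals $H_r$ and $\int J_{r-1}$ belong to $\mathcal Q_r$. By (\ref{Xi}), the coefficients of $k$ and $k^3$ in $\Xi_{r-1}$ are those of $\Omega_r$ multiplied by $r+1$ and by $r+2$ respectively. So these two pairs of coefficients are linearly independent.
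\end{proof}

\subsection{Infinitesimal deformations}

In this subsection $N$ is $2$ or $3$. A \emph{cocycle} of degree $d>N$ is a homogeneous $R\in\I$ of degree $d$ such that for every $p$ there is a homogeneous $R_p$ with
\[
[K_1,R_p]=[K_p,R].
\]
The \emph{coboundaries} $[K_1,G]$ are cocycles, with $R_p=[K_p,G]$.

\begin{lemma}\label{lem: diff}
Let $K=K_1+\dots$ and $\tilde K=K_1+\dots$ both have symmetries of the form $K_p+\dots$ for all $p$. Then the part of lowest weight of $\tilde K-K$ is a cocycle.
\end{lemma}

\begin{proof}
Call this part $R$, let $X_p,\tilde X_p$ be the symmetries, and put $W=\tilde X_p-X_p$. Then
\[
[K,W]=[\tilde X_p,\tilde K-K]=[K_p,R]+\dots.
\]
If the lowest part of $W$ has degree less than $\deg R+\deg K_p-N$, it commutes with $K_1$. It is then a multiple of some $K_q$ with $q>p$, and we subtract this multiple of $\tilde X_q$ from $\tilde X_p$. After finitely many steps we can take for $R_p$ the part of $W$ of that degree.
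\end{proof}

\begin{lemma}\label{lem: high}
A cocycle $R=O(u^{N+1})$ is a coboundary.
\end{lemma}

\begin{proof}
Suppose first that $R_2$ has no linear term, and let $R=O(u^n)$ with $n\geq N+1$. Since $\Delta_N\neq0$ in two or more variables, also $R_2=O(u^n)$. Moreover $\Delta_N\hat R_2^{(n)}$ is a non-zero multiple of $\Delta_{2N-1}\hat R^{(n)}$. By Lemma \ref{lem: coprime}, $\Delta_N$ divides $\hat R^{(n)}$. Hence $R-[K_1,G]=O(u^{n+1})$ for some $G=O(u^n)$, and $R_2-[K_2,G]$ still has no linear term. After finitely many steps we reach $R=[K_1,G]$ with $G=O(u^{N+1})$.

If $R_2$ has a linear term of the same order as some $K_q$, we subtract a multiple of $K_q$. The only other possibility is that $N=3$ and $R_2$ has a linear term of even order. In that case $[K_1,R_2]=[K_2,R]=O(u^4)$ is a cocycle, whose companion $[K_2,R_2]$ has no linear term. By the first part, $[K_1,R_2-G]=0$ for some $G=O(u^4)$. Thus $R_2-G$ is a non-zero symmetry of KdV of even degree, and there is none.
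\end{proof}

For cocycles of even degree we need to know that conservation laws persist. We use the canonical densities of \cite{MSS}.

\begin{lemma}\label{lem: cons}
Let $N=3$ and let $R$ be a cocycle. For $j=-1,0,1$ there is a functional $\Sigma_j$ such that $\p_RH_j=\p_{K_1}\Sigma_j$.
\end{lemma}

\begin{proof}
Let $\zeta^2=0$, and let $m=2p+1$ be large. The fields $\mathbf K=K_1+\zeta R$ and $\mathbf X=(K_p+\zeta R_p)/\gamma_p$ commute. Write $X'=\sum(\p X/\p u_i)\p^i$, and let $\nabla=\p_{\mathbf K}-[\mathbf K',\cdot\,]$, which is a derivation of the ring of pseudo-differential operators. Linearizing $[\mathbf K,\mathbf X]=0$ gives $\nabla\mathbf X'=\p_{\mathbf X}\mathbf K'$, an operator of order at most $d$.

Solving order by order, we find a root $\mathbf Y=Y+\zeta Z$ of $\mathbf Y^m=\mathbf X'$, with $Y=\p+\dots$ and $Z$ of order at most $d-2$. For every integer $l$ the order of $\mathbf Y^l$ is at most $l+d-3$. Since $\int\res$ is a trace,
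\[
\p_{\mathbf K}\int\res\mathbf Y^l=\int\res\nabla(\mathbf Y^l)=\frac lm\int\res\big(\mathbf Y^{l-m}\,\nabla\mathbf X'\big)=0
\]
as soon as $m>l+2d$. It follows that $F_l=\int\res Y^l$ is conserved by $K_1$, and that $\p_RF_l$ lies in the image of $\p_{K_1}$.

Modulo $\I$, the symbol of $Y^m$ is $\Omega_p/\gamma_p$. By (\ref{Omega}) this is the polynomial part of $(k^2+8u)^{m/2}$. For odd $l<m$ we therefore have
\[
\res Y^l\equiv\binom{l/2}{(l+1)/2}(8u)^{(l+1)/2}\pmod\I .
\]
Hence $F_1,F_3,F_5$ are non-zero multiples of $H_{-1},H_0,H_1$.
\end{proof}

\begin{proposition}\label{prop: cocycle}
Let $R$ be a cocycle of degree $d$. Assume that $\omega_R=0$, or that $N=3$ and $d$ is even. Then $R=[K_1,G]$ with $G\in\I$.
\end{proposition}

\begin{proof}
It suffices to show that $R$ is a coboundary. Indeed, a term $u^l$ in $G$ contributes $-u^lk$ to $\omega_R$, and for $N=3$ such a term can occur only if $d$ is odd. By Lemma \ref{lem: high}, we only have to deal with $R^{(1)},\dots,R^{(N)}$. A term $R^{(n)}$ whose symbol is divisible by $\Delta_N$ can be removed by a coboundary, without changing the terms with fewer factors.

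\smallskip
\emph{The case $N=2$.} From $\omega_R=0$ we get $R^{(1)}=0$ and $\hat R^{(2)}(k,0)=0$. Thus $\hat R^{(2)}$ is divisible by $\Delta_2=2k_1k_2$.

\smallskip
\emph{The case $N=3$, $d=2r+1$.} Let $Z$ and $B$ be the spaces of cocycles and coboundaries of degree $d$. Let $B'\subset B$ consist of the $[K_1,G]$ with $G=O(u^2)$. We count the invariants of $R$ modulo $B'$, writing $e_j$ for the elementary symmetric functions.
\begin{itemize}
\item The linear term gives one parameter.
\item The symbol $\hat R^{(2)}$ has degree $2r-1$. Modulo $\Delta_3=3e_1e_2$ it is a multiple of $e_1^{2r-1}$, which gives one parameter.
\item The symbol $\hat R^{(3)}$ has degree $2r-3$. Modulo $\Delta_3=3(e_1e_2-e_3)$ it is a polynomial in $e_1,e_2$, which gives $r-1$ parameters.
\end{itemize}
If all these parameters vanish, the proof of Lemma \ref{lem: high} shows that $R\in B'$. Hence $\dim Z/B'\leq r+1$. The coboundary $[K_1,u_{2r-2}]$ is not in $B'$, because KdV has no symmetry of even degree. Therefore
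\[
\dim Z/B\leq r .
\]
On the other hand, $R\mapsto\omega_R$ induces a map from $Z/B$ to $V_r/\langle ku^r\rangle$, a space of dimension $r$. Apply Lemma \ref{lem: diff} to KdV and to the field (\ref{model}) in which only the parameters of level $r$ are non-zero. By Proposition \ref{prop: model}, the map is onto. It is therefore injective, and $\omega_R=0$ implies $R\in B$.

\smallskip
\emph{The case $N=3$, $d$ even.} The functionals $\Sigma_j$ in Lemma \ref{lem: cons} can be taken homogeneous, and their weight is odd. Linear and quadratic functionals of odd weight vanish, so $\Sigma_j=O(u^3)$ and $\p_RH_j=O(u^3)$.

The quadratic part of $\p_RH_0=\int uR$ gives $R^{(1)}=0$, because $\int uu_d\neq0$. The quadratic part of $\p_RH_{-1}=\int R$ gives $\hat R^{(2)}(k,-k)=0$. The cubic part of $\p_RH_0$ is divisible by $\Delta_3$, so it vanishes at $(k,-k,0)$. Since $\hat R^{(2)}$ has even degree, this gives $\hat R^{(2)}(k,0)=0$. Hence $\Delta_3$ divides $\hat R^{(2)}$, and we may assume that $R=O(u^3)$.

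Now $\p_RH_j=O(u^4)$ for $j=0,1$, which forces $\Sigma_j=O(u^4)$. The quartic part of $\p_RH_j$ is then divisible by $\Delta_3$, and it vanishes at $(k,-k,k',-k')$. The polynomial $S(k,k')=\hat R^{(3)}(k,-k,k')$ is even in both variables, and the quadratic part of $H_j$ is a non-zero multiple of $\int uu_{2j}$. We obtain
\[
k'^{\,2j}S(k,k')+k^{2j}S(k',k)=0,\qquad j=0,1 .
\]
Thus $S=0$. By symmetry, $\hat R^{(3)}$ is divisible by $(k_1+k_2)(k_1+k_3)(k_2+k_3)=\Delta_3/3$.
\end{proof}

The Hamiltonian analogue is simpler.

\begin{proposition}\label{prop: Hcocycle}
Let $Q$ be a homogeneous functional of weight $W>6$ such that $\{H_1,Q_2\}=\{H_2,Q\}$ for some $Q_2$. If $W$ is odd, or if $W=2r+4$ and $\pi\omega_Q=0$, then $Q=\{H_1,G\}$ for some functional $G$.
\end{proposition}

\begin{proof}
We take $Q_2$ homogeneous, and we remove its quadratic part by subtracting a multiple of a KdV Hamiltonian. If $Q=O(u^5)$, the first part of the proof of Lemma \ref{lem: high} gives $Q=\{H_1,G\}$.

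The cubic and quartic symbols of $Q$ are polynomials in $e_2,e_3$ and in $e_2,e_3,e_4$ respectively, and in both cases $\Delta_3=-3e_3$. If $W$ is odd, there is no quadratic part. The other two symbols have odd degree, so they are divisible by $e_3$ and can be removed in turn.

If $W=2r+4$, the quadratic part gives one parameter. Modulo $e_3$, the cubic symbol is a multiple of $e_2^{r-1}$. The quartic symbol is a polynomial of degree $2r-4$ in $e_2,e_4$, which gives $\lfloor r/2\rfloor$ parameters. So the admissible $Q$, modulo those of the form $\{H_1,G\}$, form a space of dimension at most $\lfloor r/2\rfloor+2$.

The map $Q\mapsto\pi\omega_Q$ is defined on this quotient, since $[\I,\I]\subset\I^2$. By Lemma \ref{lem: flow} the elements of $\mathcal Q_r$ are admissible, so by Lemma \ref{lem: onto} the map is onto $\pi V_r$. It is therefore injective.
\end{proof}

\section{Proof of Theorems \ref{thm: general}, \ref{thm: Ham} and \ref{thm: Hodge}}\label{sec: proofs}

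\subsection{Proof of Theorem \ref{thm: general}}

Part (c) is Proposition \ref{prop: model}, after a rescaling. For (a) and (b), assume first that $\omega_K(k,0)\neq0$. By Lemma \ref{lem: N}, $N$ is $2$ or $3$.

If $N=2$, let $\tilde K$ be any integrable perturbation with $\omega_{\tilde K}=\omega_K$. If $N=3$, let $\tilde K$ be the model (\ref{model}) whose dispersion relation is the part of $\omega_K$ which is odd in $k$. In both cases the lowest part $R$ of $K-\tilde K$ is a cocycle by Lemma \ref{lem: diff}, and it satisfies the hypothesis of Proposition \ref{prop: cocycle}. Thus $R=[K_1,G]$ with $G\in\I$, and $e^{\operatorname{ad}G}K$ agrees with $\tilde K$ to a higher weight. This step changes neither integrability nor $\omega_K$, so it can be repeated. The product of the transformations converges, because their weights increase.

Hence $K$ is Miura equivalent to $\tilde K$. For $N=2$ this is (a). For $N=3$ it shows that $\omega_K$ is odd and that the class of $K$ depends only on $\omega_K$, which gives (a) and (b).

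In the general case we pass to a generic base point. Let $\mathbb K$ be the algebraic closure of $\mathbb C((z))$. The substitution $u\mapsto z+u$, followed by the subtraction of $zu_1$, maps integrable perturbations over $\mathbb C$ injectively to integrable perturbations over $\mathbb K$, and it preserves normal forms. The image of $K$ satisfies the assumption made above, since $\omega_K(k,z)\neq zk$. This proves (b). For (a), put both perturbations in normal form. Their images are Miura equivalent over $\mathbb K$, so they coincide by Lemma \ref{lem: normal}. \qed

\subsection{Proof of Theorem \ref{thm: Ham}}

We rescale so that $\omega_1(0)=1/12$, and we put $\omega_0=u$. Starting from the KdV Hamiltonians, we apply Lemma \ref{lem: flow} successively for $r=2,3,\dots$. By Lemma \ref{lem: onto}, at step $r$ we can give the prescribed values to the coefficients of $u^{r-m}$ in $\omega_m$, for all $m\in\mathcal M$ with $m\leq r$. The terms of lower weight are not affected. The process converges to a family in involution. Infinite linear combinations of its members have the required parts without derivatives.

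Let now $\bH$ and $\tilde\bH$ be two integrable Hamiltonian perturbations with the same $\omega_m$ for $m\in\mathcal M$. Both are of the form $H_1+\dots$. The lowest part of a conserved functional is conserved by KdV, so the commuting Hamiltonians are of the form $H_p+\dots$. The proof of Lemma \ref{lem: diff}, with Poisson brackets in place of commutators, shows that the lowest part $Q$ of $\bH-\tilde\bH$ is admissible in Proposition \ref{prop: Hcocycle}. Hence $Q=\{H_1,G\}$. The Hamiltonian flow of $G$ gives a canonical transformation which removes $Q$, and we iterate as before. \qed

\subsection{Proof of Theorem \ref{thm: Hodge}}

Every Poisson operator $P=\p+O(\e)$ can be reduced to $\p$ by a Miura transformation \cite{Getzler,DMS}. We do this for the given deformation and for the Hodge hierarchies.

\paragraph{The dispersion relation of a tau-symmetric deformation.}
A conserved functional is determined by its part without derivatives. Hence $\bH_{-1}=\int u$ and $\bH_0=\int u^2/2$, and $\bh_{-1}=u+\p B$ for some $B$. Taking $q=0$ in (\ref{tau}) gives
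\begin{equation}\label{flux}
\p\bh_{p-1}=\p_{X_p}\bh_{-1}.
\end{equation}
For $p=1$ we get $\bh_0=\delta\bH_1/\delta u+\p_{X_1}B$. After integration,
\[
\int\frac{u^2}{2}=\frac{\p\bH_1}{\p u}+\Big\{\int B,\bH_1\Big\}.
\]
The last term has zero dispersion relation, so $\p_u\omega_{X_1}=k$. Thus all the coefficients $\omega_m$ are constants. By Theorem \ref{thm: general}(b) we have $\omega_1\neq0$, and we rescale so that $\omega_1=1/12$.

\paragraph{The dispersion relation of the Hodge hierarchy.}
The hierarchy is determined by its solution $w$. Indeed, at $\e=0$ we have $\p_x^nw=\delta_{n1}+t_n+O(t^2)$, so $w$ satisfies no relation with coefficients in $\A$. By the dimension constraint, (\ref{hodge}) is invariant under
\[
t_i\mapsto\lambda^{i-1}t_i,\qquad s_l\mapsto\lambda^{2l-1}s_l,\qquad \e^2\mapsto\lambda^{-3}\e^2 .
\]
It follows that $\omega_m$ is homogeneous of degree $m-1$ in $s$, where $\deg s_l=2l-1$. In particular $\omega_1=1/12$, and
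\begin{equation}\label{triangular}
\omega_{2l}=\kappa_ls_l+(\mbox{a polynomial in }s_1,\dots,s_{l-1}).
\end{equation}
To compute $\kappa_l$ we use the formula of Faber and Pandharipande \cite{FP},
\[
\frac{\p e^{\mathcal H}}{\p s_l}=\beta_l\Big(\p_{t_{2l}}-\sum_{i\geq0}t_i\p_{t_{i+2l-1}}+\frac{\e^2}{2}\sum_{i=0}^{2l-2}(-1)^i\p_{t_i}\p_{t_{2l-2-i}}\Big)e^{\mathcal H},
\]
where $\beta_l=B_{2l}/(2l)!\neq0$ and $B_{2l}$ is the Bernoulli number. At $s=0$ the second derivatives of $\e^2\mathcal H$ are the $\Theta_{pq}$ evaluated at $w$ \cite{Kon}. With $\varphi_i=\e^2\p_{t_i}\mathcal H$, we get
\[
\frac{\p w}{\p s_l}\Big|_{s=0}=\beta_l\Big(G-\sum_it_iK_{i+2l-1}+\sum_i(-1)^i\varphi_iK_{2l-2-i}\Big),
\]
where $G$ is a differential polynomial without constant term.

The derivative of the flow $X_1$ with respect to $s_l$ is obtained by applying $\p_{t_1}-K_1'$ to this expression. The term $G$ gives $[K_1,G]=O(u^2)$. For any function $\varphi$,
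\[
(\p_{t_1}-K_1')(\varphi K_j)=\varphi_{t_1}K_j-[K_1',\varphi]K_j .
\]
This is $O(u^2)$ for $\varphi=\varphi_i$, and it vanishes for $\varphi=t_i$ with $i\geq2$. The terms with $t_1$ and $t_0$ contribute $-K_{2l}+(u+\p^2/4)K_{2l-1}$. Therefore
\[
\kappa_l=\beta_l\Big(\frac{\gamma_{2l-1}}{4}-\gamma_{2l}\Big)=4l\,\beta_l\gamma_{2l}\neq0 .
\]
For example $\kappa_1=1/720$. By (\ref{triangular}), exactly one Hodge hierarchy has the same constants $\omega_2,\omega_4,\omega_6,\dots$ as the given deformation.

\paragraph{The tau-structures.}
By Theorem \ref{thm: Ham}, a canonical transformation identifies the two Hamiltonians $\bH_1$, and with them all the $\bH_p$. Let $\bh_p$ and $\tilde\bh_p$ be the two families of densities. Then $\tilde\bh_{-1}-\bh_{-1}=\p B$ for some $B$ without constant term. By (\ref{flux}),
\[
\tilde\bh_{p-1}-\bh_{p-1}=\p_{X_p}B .
\]
Integrating, we see that $\int B$ is conserved, so that $\int B=\sum_{q\geq-1}\alpha_q\bH_q$ for some constants $\alpha_q$.

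Let $Y=\sum\alpha_qX_{q+1}$. The canonical transformation $\exp\p_Y$ preserves all the $\bH_p$. By (\ref{flux}), it maps $\bh_{-1}$ to $\bh_{-1}+\p B'$, where
\[
B'=\sum_{n\geq0}\frac{\p_Y^n}{(n+1)!}\sum_q\alpha_q\bh_q,\qquad \int B'=\int B .
\]
After applying it to the first family we have $B=\p A$ for some $A$. This is the required equivalence. \qed

\section{Proof of Theorem \ref{thm: counter}}\label{sec: counter}

\subsection{The obstruction complex}

We look for commuting Hamiltonians $\bH_f$ which depend linearly on the function $f$ in (\ref{Lm}). We replace $f^{(m)}(u)$ by odd variables $\theta_m$, $m\geq-2$, with $\p\theta_m/\p u=\theta_{m+1}$. The commutativity of all the $\bH_f$ then follows from the single equation $\{\bH,\bH\}=0$. The unperturbed Hamiltonian is $\int\theta_{-2}$, and its flow is $\theta_0u_1$.

Let $\mathcal C$ be the algebra of polynomials in $u_1,u_2,\dots$ and $\theta_1,\theta_2,\dots$. A monomial has \emph{type} $(q,D,n)$ if it has $q$ factors $\theta_m$ and $D$ derivatives, and if $n$ is the number of factors $u_j$ minus the sum of the indices of the $\theta_m$. The operator $\p$ raises $D$ by one and preserves $q$ and $n$. Its kernel consists of the constants. We put
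\[
\dd_0=\sum_{m\geq1}\theta_mL_m,\qquad \dd_1=\dd_0-\theta_1u_1 .
\]
Both operators raise $q$ and $D$ by one and preserve $n$. By (\ref{Lm}), for $\alpha\in\mathcal C$,
\begin{equation}\label{dd}
\p_{\theta_0u_1}\int\alpha=\int\dd_1\alpha,\qquad \p\,\dd_0=\dd_1\p,\qquad \dd_1(u_1\alpha)=u_1\dd_0\alpha .
\end{equation}

Let $x_m=d^mx/du^m$ be the derivatives of the inverse function. Then $x_1=1/u_1$, and the polynomials in $u_1^{\pm1},u_2,\dots$ are the polynomials in $x_1^{\pm1},x_2,\dots$. The flow $u_t=f(u)u_x$ becomes $x_t=-f(u)$, so that $L_m=-\p/\p x_m$. In particular the $L_m$ commute and $\dd_0^2=\dd_1^2=0$.

\begin{lemma}\label{lem: vanish}
Let $i\in\{0,1\}$, $q\geq2$ and $q+1<D\leq3n$. Every $\dd_i$-closed element $\alpha\in\mathcal C$ of type $(q,D,n)$ is $\dd_i$-exact in $\mathcal C$.
\end{lemma}

\begin{proof}
Identify $\theta_m$ with $-dx_m$. By (\ref{dd}), $u_1^{-i}\alpha$ is a closed differential form in the variables $x_m$. It is homogeneous of degree $q+i-D\neq0$ under the dilation of all the $x_m$, so it is exact by Cartan's formula. Thus $\alpha=\dd_i\beta$ with $\beta\in\mathcal C[u_1^{-1}]$ of type $(q-1,D-1,n)$. We show that the pole of $\beta$ at $u_1=0$ can be removed.

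Let $u_1^{-e}\beta_0$ be the most singular part of $\beta$, with $e\geq1$ and $\beta_0$ independent of $u_1$. Then $\bar\dd\beta_0=0$, where $\bar\dd=\sum\theta_m\bar L_m$ and $\bar L_m$ is the reduction of $L_m$ modulo $u_1$. By Fa\`a di Bruno's formula, $L_mu_j$ is the sum of the products $u_{|S_1|}\cdots u_{|S_{m+1}|}$ over all partitions of a set of $j+1$ elements into $m+1$ blocks $S_l$. Hence
\[
\bar L_mu_j=0\quad\mbox{for }j\leq2m,\qquad \bar L_mu_{2m+1}=(2m+1)!!\,u_2^{m+1},
\]
and $\bar L_mu_j$ depends only on variables of index less than $j$. So the $\bar L_m$ are commuting, locally nilpotent derivations of $\mathbb C[u_2^{\pm1},u_3,\dots]$.

Over this ring $\bar\dd$ is exact in positive degrees. To see this, put $y_m=u_{2m+1}/\big((2m+1)!!\,u_2^{m+1}\big)$, so that $\bar L_my_m=1$ and $\bar L_ly_m=0$ for $l>m$. The operator
\[
I_m=\sum_{l\geq0}\frac{(-1)^ly_m^{l+1}}{(l+1)!}\,\bar L_m^{\,l}
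\]
is a right inverse of $\bar L_m$, and it commutes with $\bar L_l$ for $l>m$. Consider a closed element $\theta_m\xi+\xi'$, where $\xi$ and $\xi'$ involve only $\theta_1,\dots,\theta_{m-1}$. It is annihilated by $\bar L_l$ for all $l>m$. Subtracting $\bar\dd(I_m\xi)$ removes $\theta_m$ without introducing higher indices, and we conclude by induction on $m$.

We thus have $\beta_0=\bar\dd\gamma$, where $\gamma$ may a priori contain negative powers of $u_2$. We can assume that $u_1^{-e}\gamma$ has type $(q-2,D-2,n)$. For each of its monomials $u_1^{-e}u_2^b\,u_{j_1}\cdots u_{j_l}\theta_{m_1}\cdots\theta_{m_{q-2}}$, with all $j_a\geq3$,
\[
0\leq3n-(D-2)=b-2e-\sum_a(j_a-3)-3\sum_am_a\leq b .
\]
So $\gamma\in\mathcal C$. Replacing $\beta$ by $\beta-\dd_i(u_1^{-e}\gamma)$ lowers the order of the pole, and after finitely many steps $\beta\in\mathcal C$.
\end{proof}

\subsection{Construction of the hierarchy}

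Let $g\geq9$. We solve $\{\bH,\bH\}=0$ in the form
\[
\bH=\int\theta_{-2}+\sum_{j\geq1}\int\eta_j,\qquad \eta_j\in\mathcal C\mbox{ of type }(1,2gj,n_j),\qquad n_j=2+j(g-3).
\]
Since $L_1u_1=u_1^2$, $L_1u_2=3u_1u_2$ and $L_2u_2=u_1^3$, the element
\[
\eta_1=\frac{1}{3g-2}\,\dd_1\Big(\frac{u_2^g}{u_1}\Big)=\theta_1u_2^g+\frac{g}{3g-2}\,\theta_2u_1^2u_2^{g-1}
\]
lies in $\mathcal C$ and is $\dd_1$-closed. This solves the equation at the first order.

Suppose that $\eta_1,\dots,\eta_{j-1}$ have been found. The first remaining term in $\{\bH,\bH\}$ is $\int\alpha$, with $\alpha\in\mathcal C$ of type $(2,2gj+1,n_j)$. The Jacobi identity $\{\bH,\{\bH,\bH\}\}=0$ and (\ref{dd}) give $\dd_1\alpha=\p\beta$, with $\beta$ of type $(3,2gj+1,n_j)$.

Here $\beta$ belongs to $\mathcal C$. Otherwise, let $m\leq0$ be the least index such that $\theta_m$ occurs in $\beta$. Differentiating $\p\beta\in\mathcal C$ with respect to $\theta_m$ gives $\p(\p\beta/\p\theta_m)=0$. This is impossible, since $\p\beta/\p\theta_m$ is non-zero and of degree two in the odd variables.

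Next, $\p\,\dd_0\beta=\dd_1\p\beta=0$, so that $\dd_0\beta=0$. Because $g\geq9$,
\[
2gj+1\leq6+3j(g-3)=3n_j\qquad\mbox{for all }j .
\]
Lemma \ref{lem: vanish} therefore gives $\beta=\dd_0\gamma$. The element $\alpha-\p\gamma$ is then $\dd_1$-closed, and by the same lemma it is $\dd_1$-exact. Adding $\int\eta_j$ to $\bH$ changes the term under consideration by $\pm2\int\dd_1\eta_j$. We can thus choose $\eta_j$ so as to cancel it, which completes the induction.

\medskip

For $p\geq-1$, let $\bH_p$ be obtained from $\bH$ by substituting the $(m+2)$-th derivative of $u^{p+2}/(p+2)!$ for $\theta_m$. These functionals are in involution. Since $\mathcal C$ involves only the $\theta_m$ with $m\geq1$, and does not involve $u$ itself,
\[
\bH_{-1}=\int u,\qquad \bH_0=\int\frac{u^2}{2},\qquad \frac{\p\bH_p}{\p u}=\bH_{p-1},
\]
and $\bH_1$ has the form stated in the theorem.

Put $\bh_{p-1}=\delta\bH_p/\delta u$, which is a density for $\bH_{p-1}$. The operators $\bh_{p-1}'$ are symmetric. Hence the variational derivative of $\{\bH_p,\bH_q\}=0$ reads $\bh_{p-1}'\p\bh_{q-1}=\bh_{q-1}'\p\bh_{p-1}$, which is (\ref{tau}).

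Every monomial of $\eta_j$ has at least $n_j+1\geq g$ factors $u_l$ with $l\geq1$. Therefore $\omega_{X_1}=uk$, and $X_1$ is not Miura equivalent to a rescaled Hodge flow. Finally,
\[
X_1=uu_1+g\,\p^3\big(u_2^{g-1}\big)+(\mbox{terms with more than $2g+1$ derivatives}).
\]
The second term is non-zero and does not depend on $u_1$. It is therefore unchanged when $X_1$ is brought to normal form. By Lemma \ref{lem: normal}, applied with $K=uu_1$, the flow $X_1$ is not Miura equivalent to the Hopf equation. \qed

\begin{thebibliography}{99}
\bibitem{ALM} A. Arsie, P. Lorenzoni and A. Moro, On integrable conservation laws, Proc. R. Soc. A 471 (2015), 20140124.
\bibitem{BBL} T. Bargheer, N. Beisert and F. Loebbert, Long-range deformations for integrable spin chains, J. Phys. A 42 (2009), 285205.
\bibitem{BPS} A. Buryak, H. Posthuma and S. Shadrin, A polynomial bracket for the Dubrovin--Zhang hierarchies, J. Differential Geom. 92 (2012), 153--185.
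\bibitem{BR} A. Buryak and P. Rossi, Deformations of the Riemann hierarchy and the geometry of $\overline{\mathcal M}_{g,n}$, preprint (2025).
\bibitem{CPS} G. Carlet, H. Posthuma and S. Shadrin, The bi-Hamiltonian cohomology of a scalar Poisson pencil, Bull. London Math. Soc. 48 (2016), 617--627.
\bibitem{CG} T. Claeys and T. Grava, Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann-Hilbert approach, Comm. Math. Phys. 286 (2009), 979--1009.
\bibitem{DMS} L. Degiovanni, F. Magri and V. Sciacca, On deformation of Poisson manifolds of hydrodynamic type, Comm. Math. Phys. 253 (2005), 1--24.
\bibitem{Dickey} L. A. Dickey, Soliton Equations and Hamiltonian Systems, 2nd ed., World Scientific, 2003.
\bibitem{Dub1} B. Dubrovin, On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: universality of critical behaviour, Comm. Math. Phys. 267 (2006), 117--139.
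\bibitem{Dub2} B. Dubrovin, Hamiltonian PDEs: deformations, integrability, solutions, J. Phys. A 43 (2010), 434002.
\bibitem{DLYZ} B. Dubrovin, S.-Q. Liu, D. Yang and Y. Zhang, Hodge integrals and tau-symmetric integrable hierarchies of Hamiltonian evolutionary PDEs, Adv. Math. 293 (2016), 382--435.
\bibitem{FP} C. Faber and R. Pandharipande, Hodge integrals and Gromov--Witten theory, Invent. Math. 139 (2000), 173--199.
\bibitem{Getzler} E. Getzler, A Darboux theorem for Hamiltonian operators in the formal calculus of variations, Duke Math. J. 111 (2002), 535--560.
\bibitem{Kod} Y. Kodama, Normal forms for weakly dispersive wave equations, Phys. Lett. A 112 (1985), 193--196.
\bibitem{KM} Y. Kodama and A. V. Mikhailov, Obstacles to asymptotic integrability, in: Algebraic Aspects of Integrable Systems, Birkh\"auser, 1997.
\bibitem{Kon} M. Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function, Comm. Math. Phys. 147 (1992), 1--23.
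\bibitem{LZ1} S.-Q. Liu and Y. Zhang, On quasi-triviality and integrability of a class of scalar evolutionary PDEs, J. Geom. Phys. 57 (2006), 101--119.
\bibitem{LZ2} S.-Q. Liu and Y. Zhang, Bihamiltonian cohomologies and integrable hierarchies I: a special case, Comm. Math. Phys. 324 (2013), 897--935.
\bibitem{MSS} A. V. Mikhailov, A. B. Shabat and V. V. Sokolov, The symmetry approach to classification of integrable equations, in: What is Integrability?, Springer, 1991.
\bibitem{SW} J. A. Sanders and J. P. Wang, On the integrability of homogeneous scalar evolution equations, J. Differential Equations 147 (1998), 410--434.
\bibitem{SZ} F. A. Smirnov and A. B. Zamolodchikov, On space of integrable quantum field theories, Nuclear Phys. B 915 (2017), 363--383.
\bibitem{YZ} D. Yang and D. Zagier, Mapping partition functions, preprint (2023).
\bibitem{ZS} V. E. Zakharov and E. I. Schulman, Degenerative dispersion laws, motion invariants and kinetic equations, Physica D 1 (1980), 192--202.
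\end{thebibliography}

\end{document}
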